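\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[margin=1.025in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\theoremstyle{remark}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\length}{length}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Lipschitz and quasisymmetric maps of the Menger sponge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the only bi-Lipschitz homeomorphisms of the standard Menger sponge are the $48$ symmetries of the cube, and that every bi-Lipschitz homeomorphism between connected open subsets of the sponge is a similarity. The same conclusions hold for quasisymmetric homeomorphisms that are H\"older continuous of every order less than one, or that do not increase the Hausdorff dimension of any compact set. The main tools are a structure theorem for separating sets of minimal dimension and a unique continuation theorem for maps that do not expand the intrinsic metric. The question whether all quasisymmetric homeomorphisms of the sponge are isometries is not decided here.
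\tableofcontents
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this article is to determine the bi-Lipschitz homeomorphisms of the Menger sponge $M$. Recall that $M$ is obtained from the unit cube by dividing it into $27$ congruent cubes, keeping the $20$ that meet an edge, and iterating. Topologically the sponge is very flexible: by a theorem of Anderson \cite{An58} its homeomorphism group is transitive. Thus corners, edges and faces have no topological meaning. We ask how much metric control on a homeomorphism is needed before it has to respect them.

In the plane the answer is known. Bonk and Merenkov \cite{BM13} proved that every quasisymmetric homeomorphism of the standard Sierpi\'nski carpet is an isometry. Other planar carpets are treated in \cite{BM20, WW}, and complements of round balls in any dimension in \cite{BKM09}. These results start from the fact that homeomorphisms permute the peripheral circles or spheres, and the sponge has no such peripheral structure. Rigid Menger curves do occur as boundaries of Fuchsian buildings, by the work of Bourdon and Pajot \cite{BP00} and Xie \cite{Xi06}, and quasisymmetrically co-Hopfian Menger curves were constructed by Hakobyan \cite{Ha}. The proofs for buildings rely on a Loewner metric on the boundary, see also the survey \cite{Kl06}. The sponge has the combinatorial Loewner property \cite{BK13} and carries self-similar $p$-energies \cite{Mu}, but it is not known to be quasisymmetric to a Loewner space, and the carpet has recently been shown not to be \cite{CJQ}. As far as we know, the analogue of the Bonk--Merenkov theorem for the standard sponge has been open even for bi-Lipschitz maps.

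We settle the bi-Lipschitz problem, and we do so in local form. A quasisymmetric homeomorphism between connected open subsets of $M$ that is locally Lipschitz is the restriction of a similarity, see Theorem \ref{T:Lip} and Corollary \ref{C:local}. In particular the bi-Lipschitz group of $M$ has order $48$. It follows that $M$ is not bi-Lipschitz equivalent to the limit set of a Kleinian group, nor to the boundary of a hyperbolic group with a visual metric.

Our second result concerns arbitrary quasisymmetric maps. If such a map is not a similarity, then it expands distances by a definite power on a Cantor set of positive dimension, see Theorem \ref{T:dimension}. Hence a quasisymmetric homeomorphism of $M$ is an isometry as soon as it does not increase the Hausdorff dimension of compact sets, or as soon as it is H\"older continuous of every order less than one. We have not been able to remove these last hypotheses, so the full quasisymmetric problem remains open.

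The proof plays lengths of curves against sizes of cuts. Let $C$ be the middle thirds Cantor set. The sponge contains the bundle of segments $C\times C\times[0,1]$, and it is disconnected by a single cross section of this bundle, the wall $C\times C\times\{1/2\}$. We show that every separating set of finite Hausdorff measure in dimension $\log 4/\log 3$ looks like a wall at suitable places and scales. Given a Lipschitz map, we zoom in where its stretch is nearly maximal, use the result on cuts to see that a wall is mapped to a wall, and deduce that the map is a similarity on some small cell. Looking at the place of maximal distortion is an idea that goes back to the work of Cooper and Pignataro \cite{CP88} on Cantor sets, see also \cite{FM92}, and passing to blow-ups is standard in this subject, cf. \cite{BM13, DS97}. For Cantor sets the information gained on one cell says nothing about the others. On the sponge it spreads. To prove this we iterate the map and obtain a retraction in the limit. If the retract had a boundary, this boundary would be a cut of minimal dimension, and we show that the fixed set of such a retraction cannot end at a wall.

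Section \ref{S:cells} fixes the notation and contains three elementary lemmas. Separating sets are studied in Section \ref{S:cuts} and fixed sets in Section \ref{S:fixed}. Lipschitz rigidity is proved in Section \ref{S:Lip}, and the result on dimension distortion in Section \ref{S:dimension}. Some routine geometric facts are verified in an appendix.

Throughout, distances, diameters and lengths refer to the norm $|x|=|x_1|+|x_2|+|x_3|$, and likewise in $\R^2$. The main results do not depend on this choice, but the proofs do.

\section{Cells and the intrinsic metric}\label{S:cells}

For $j\geq 1$ let $G_j:=3^{-j}(3\Z+(1,2))$ be the union of the open middle thirds of generation $j$. Set
\[P:=\left\lbrace x\in\R^3\ |\ \text{for each $j\geq 1$ at most one coordinate of $x$ lies in $G_j$}\right\rbrace.\]
The \emph{Menger sponge} is $M:=P\cap[0,1]^3$, and we have $P=\Z^3+M$ and $3P\subset P$. We write $C:=[0,1]\setminus\bigcup_j G_j$ and $D:=C\times C$. The definition shows that
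\begin{equation}\label{E:replace}
\text{a point of $M$ stays in $M$ if one coordinate is replaced by an element of $C$.}
\end{equation}

A \emph{grid cell of level} $n\geq 0$ is a set $Q=3^{-n}(u+M)$ with $u\in\Z^3$. It contains the vertices and edges of the cube $3^{-n}(u+[0,1]^3)$. Its \emph{faces} are its intersections with the faces of this cube, and they are Sierpi\'nski carpets. By $Q^\circ$ we denote its intersection with the open cube. It is the union of $20$ grid cells of level $n+1$, its \emph{children}. A \emph{chart} of $Q$ is one of the $48$ similarities from $M$ onto $Q$. A \emph{cell of} a set $X$ is a grid cell contained in $X$, and a \emph{cell} is a cell of $M$. If $X$ is a union of grid cells of one level, then the cells of $X$ of a large level that contain a given point form a small connected neighborhood of this point in $X$. A \emph{triadic similarity} is a map
\[x\mapsto 3^kAx+b,\qquad k\in\Z,\quad b\in\Z[\tfrac13]^3,\]
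where $A$ is a signed permutation matrix. These maps form a group. Elements of $\Z[\frac13]$ are called \emph{triadic}.

The set $L:=D\times[0,1]\subset M$ is the \emph{vertical bundle}, and the segments $\{c\}\times[0,1]$, $c\in D$, are its \emph{lines}. Using charts we obtain three bundles in each grid cell, one for each coordinate direction. Let
\[\alpha:=\log 4/\log 3,\]
and let $\cH$ be the $\alpha$-dimensional Hausdorff measure, normalized so that its restriction $\nu$ to $D$ has mass one. Then $\nu$ is the square of the natural probability measure on $C$. Proportions of lines in a bundle refer to $\nu$, and $L$ carries the measure $\nu\otimes dt$.

The set $D$ is covered by $4^n$ disjoint squares of side $3^{-n}$. The $12^n$ cells of level $n$ that lie over these squares are called \emph{column cells}. The \emph{wall} of $M$ is
\[W:=M\cap\{x_3=\tfrac12\}=D\times\{\tfrac12\},\]
and the wall of a grid cell is defined by scaling and translation. The $4^n$ column cells of level $n$ that meet $W$ are the \emph{wall cells}. They are pairwise disjoint and cover $M\cap\{|x_3-\frac12|<\frac12 3^{-n}\}$. Consequently a wall cell with its top and bottom faces removed is open in $M$. We will use the particular wall cell
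\[B_0:=M\cap\left([\tfrac29,\tfrac13]^2\times[\tfrac49,\tfrac59]\right)\subset M^\circ.\]

The \emph{intrinsic metric} $d(x,y)$ is the infimum of the lengths of curves in $M$ from $x$ to $y$. For a continuous map $f:M\to\R^3$ put
\[\lip(f):=\sup\left\lbrace \frac{|f(p)-f(q)|}{|p-q|}\ \Big|\ [p,q]\text{ is an edge of a cell}\right\rbrace.\]
We call $f$ \emph{nonexpanding} if $\lip(f)\leq 1$. A family of grid cells of one level is \emph{face-connected} if any two members are joined by a chain of members in which consecutive ones share a face. The following lemma is proved in the appendix.

\begin{lemma}\label{L:basic}\mbox{}
\begin{enumerate}
\item[(i)] The metric $d$ is bi-Lipschitz equivalent to the norm metric on $M$.
\item[(ii)] The set $M^\circ$ is connected and dense in $M$.
\item[(iii)] The cells of level $n$ that contain a given point are face-connected, and so is the family of all cells of level $n$.
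\item[(iv)] If $f:M\to\R^3$ is continuous and $\lip(f)<\infty$, then $\length(f\circ\gamma)\leq\lip(f)\length(\gamma)$ for every rectifiable curve $\gamma$ in $M$. In particular $f$ is Lipschitz.
\end{enumerate}
\end{lemma}

When we say that a map \emph{fixes} a set, we always mean that it fixes it pointwise.

\begin{lemma}\label{L:box}
Let $f:M\to\R^3$ be nonexpanding and let $\Pi=\prod_{i=1}^3[a_i,b_i]$, where $a_i\leq b_i$ are elements of $C$. If $f$ fixes the vertices of $\Pi$, then it fixes $M\cap\Pi$.
\end{lemma}

\begin{proof}
A segment parallel to an axis is the only shortest curve between its endpoints. Hence $f$ fixes such a segment in $M$ whenever it fixes the endpoints. Three applications of this fact show that $f$ fixes $C^3\cap\Pi$. Let $I$ be the cube of a cell of level one that meets $\Pi$. The vertices of the box $\Pi\cap I$ lie in $C^3\cap\Pi$, and after rescaling $I$ to the unit cube their coordinates lie again in $C$. So the hypothesis is inherited by this cell. By induction every cell that meets $\Pi$ contains a fixed point, and the lemma follows by continuity.
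\end{proof}

\begin{lemma}\label{L:stable}
Let $f:M\to P$ be nonexpanding and suppose that $|f(x)-x|<1/100$ for all $x\in M$. Then $f$ fixes $M\cap[\frac19,\frac89]^3$.
\end{lemma}

\begin{proof}
We first show that $f=(f_1,f_2,f_3)$ fixes the vertices of $[\frac13,\frac23]^3$, using only the bound $|f(x)-x|<1/6$. The boundary of each face of this cube is a square loop in $M$ of length $4/3$. Consider the loop in the plane $x_3=1/3$. On its side $x_1=1/3$ there is a point $p$ with $f_2(p)=1/2$. Since $1/2\in G_1$ and $f(p)\in P$, we have $f_1(p)\leq 1/3$. In the same way $f_1\geq 2/3$ somewhere on the opposite side. Thus $f_1$ has variation at least $2/3$ along the loop, and so has $f_2$. As the image has length at most $4/3$, the function $f_3$ is constant on the loop and $f_1(p)=1/3$. By symmetry $f_1$ is constant on the loop in the plane $x_1=1/3$, which contains $p$. So $f_1=1/3$ on that loop. The other five loops are treated alike, and the vertices are fixed.

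Applied to the eight corner children of $M$, this shows that $f$ fixes the vertices of $[\frac19,\frac89]^3$. Now use Lemma \ref{L:box}.
\end{proof}

Openness of maps will enter only through the next lemma. For an open subset $V$ of $M$ we write $\partial V:=\overline V\setminus V$.

\begin{lemma}\label{L:cover}
Let $V\subset M$ be open and let $X$ be a union of grid cells of one level.
\begin{enumerate}
\item[(i)] Let $g:\overline V\to X$ be continuous with $g(V)$ open in $X$. A connected subset of $X$ that meets $g(V)$ and misses $g(\partial V)$ is contained in $g(V)$.
\item[(ii)] Let $g_k$ be maps as in (i) that converge uniformly to $g$. If $x\in V$ and $g(x)\notin g(\partial V)$, then some neighborhood of $g(x)$ in $X$ is contained in $g_k(V)$ for all large $k$, and hence in $g(\overline V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $g(V)\setminus g(\partial V)$ is open and closed in $X\setminus g(\partial V)$, which gives (i). For (ii) apply (i) to $g_k$ and a compact connected neighborhood of $g(x)$ that misses $g(\partial V)$.
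\end{proof}

\section{Separating sets of minimal dimension}\label{S:cuts}

The wall $W$ separates $M$ and has finite measure $\cH$. In this section we prove that any compact set with these two properties separates like a wall at suitable places.

\begin{theorem}\label{T:cut}
Let $S\subset M$ be compact with $\cH(S)<\infty$. Suppose that $M\setminus S$ is the disjoint union of two nonempty open sets, whose points we call black and white. Then there are charts $s_k$ of cells with levels tending to infinity such that for almost every $x\in L$ and all sufficiently large $k$, depending on $x$, the point $s_k(x)$ is black if $x_3<1/2$ and white if $x_3>1/2$.
\end{theorem}

We recall the facts on Hausdorff measures that will be needed. The projection $\pi:L\to D$ is $1$-Lipschitz, so that
\begin{equation}\label{E:count}
\int_D\#\left(E\cap\pi^{-1}(c)\right)\nu(dc)\leq\cH(E)
\end{equation}
for Borel sets $E\subset L$, see \cite[2.10.11]{Fe69}. For a finite Borel measure $\mu$ write
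\[\Theta(\mu,x):=\limsup_{r\to0}r^{-\alpha}\mu(B(x,r)).\]
If $E$ is a Borel set with $\cH(E)<\infty$, then $\Theta(\cH|_E,x)$ is finite for $\cH$-a.e. $x\in E$ and zero for $\cH$-a.e. $x\notin E$, and moreover $\Theta(\mu,x)>0$ for $\mu$-a.e. $x\in E$. See \cite[Theorems 6.2 and 6.9]{Ma95}.

In the situation of Theorem \ref{T:cut} define the \emph{weight} of a cell $Q$ of level $n$ by
\[w(Q):=4^n\cH(S\cap Q).\]
The weight of a child is at most $4w(Q)$. By (\ref{E:count}), in each bundle of $Q$ the proportion of lines that meet $S$ is at most $w(Q)$, and almost every line meets $S$ in a finite set. We call $Q$ \emph{light} if $w(Q)<1/100$.

\begin{lemma}\label{L:light}\mbox{}
\begin{enumerate}
\item[(i)] For a light cell $Q$ there is a unique color such that in each bundle of $Q$ a proportion at least $1-4w(Q)$ of the lines is entirely of this color. We call it the color of $Q$.
\item[(ii)] Two light cells have the same color if one is a child of the other, or if they are of the same level and share a face.
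\item[(iii)] Some cell has a bundle in which a positive proportion of the lines contains points of both colors.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we may rescale and assume $Q=M$. Let $p$ and $q$ be independent random points of $C^3$ with the natural distribution. The path
\[p\to(q_1,p_2,p_3)\to(q_1,q_2,p_3)\to q\]
runs along three lines, each distributed according to $\nu$ in its bundle. With probability at least $1-3w(Q)$ all three miss $S$, and then $p$ and $q$ have the same color. Therefore one of the colors has probability at least $1-3w(Q)$. The line through $p$ in a given direction misses $S$ with probability at least $1-w(Q)$, and (i) follows.

If two cells share a face, the lines of their bundles perpendicular to this face meet in pairs. A child has a bundle whose lines are pieces of one quarter of the lines in a bundle of the parent. In both cases (i) provides two lines that meet and have the respective colors of the two cells. This proves (ii).

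Suppose (iii) fails. Then in every bundle almost every line has a single color outside a finite set. The four points of the path above are almost surely not in $S$, so the argument for (i) shows that each cell has one color which is carried by almost all lines of its three bundles. As in (ii), it passes this color to its children. So all cells have the same color. This is impossible, because some cell is entirely black and some cell is entirely white.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cut}]
\emph{Step 1: Choice of the cells.} By Lemma \ref{L:light} (iii) we may pass to a cell, with a suitable chart, and assume the following for some $\delta>0$. The Borel set $S_0$ of points $(c,t)\in S\cap L$ such that $\delta<t<1-\delta$, the segment $\{c\}\times(t-\delta,t)$ is black, and the segment $\{c\}\times(t,t+\delta)$ is white, meets a positive proportion of the lines of $L$. The measure
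\[\mu(E):=\int_D\#\left(E\cap S_0\cap\pi^{-1}(c)\right)\nu(dc)\]
is nonzero and bounded by $\cH|_{S_0}$. Hence there is a point $x\in S_0$ with
\[\Theta(\mu,x)>0,\qquad\Theta(\cH|_S,x)<\infty,\qquad\Theta(\cH|_{S\setminus L},x)=0.\]
By the first condition there is $a>0$ such that for infinitely many $n$ some column cell of level $n$ within distance $3^{-n}$ of $x$ has measure $\mu$ at least $a4^{-n}$. Rescale this cell, together with the cells immediately below and above it, to
\[T:=(M-e_3)\cup M\cup(M+e_3),\]
and put $L_T:=D\times[-1,2]$. Along a sequence of $n$ we obtain compact sets $S_n\subset T$ and colorings of $T\setminus S_n$ such that
\begin{equation}\label{E:Sn}
\cH(S_n)\leq K,\qquad\cH(S_n\setminus L_T)\to0,
\end{equation}
with a constant $K$. For large $n$ a line meets $S_0$ at most once within the chosen cell. Therefore
\begin{equation}\label{E:change}
\nu\left\lbrace c\in D\ |\ \{c\}\times[-1,0)\text{ is black and }\{c\}\times(1,2]\text{ is white}\right\rbrace\geq a.
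\end{equation}
Let $w_n$ denote the weight with respect to $S_n$. Since a point lies in at most eight cells of one level,
\begin{equation}\label{E:total}
\sum_{Q\subset T\text{ of level }k}w_n(Q)\leq 8K4^k.
\end{equation}

\emph{Step 2: The limit coloring.} By (\ref{E:Sn}) each cell of $T$ that misses $L_T$ is light for large $n$. After passing to a subsequence, its color is eventually constant. By Lemmas \ref{L:basic} (iii) and \ref{L:light} (ii), all small cells of $T$ that contain a point $y\in T\setminus L_T$ have the same eventual color $\kappa(y)$. The function $\kappa$ is locally constant on $T\setminus L_T$.

A column cell $Q$ of $T$ has twelve children that are column cells. We call the other eight its \emph{rungs}. Four rungs lie in the bottom third of $Q$, one along each vertical face, and they alternate in a cycle with four column children. Each of these column children touches two rungs, along two adjacent vertical faces. The same holds in the top third. For a rung $H$ we have $H^\circ\subset H\setminus L_T$. By Lemma \ref{L:basic} (ii) the set $H\setminus L_T$ is connected, so $\kappa$ has a constant value on it, the \emph{limit color} of $H$. A rung has a child that misses $L_T$. Two applications of Lemma \ref{L:light} (ii) therefore show that for fixed $Q$ and large $n$,
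\begin{equation}\label{E:rungs}
\text{if $w_n(Q)<1/1600$, the color of $Q$ is the limit color of each of its rungs.}
\end{equation}

Call a column cell \emph{mixed} if it has two adjacent vertical faces such that, outside $L_T$, the function $\kappa$ is black on one and white on the other. The rungs along these faces have the corresponding limit colors. So both in the bottom and in the top third at least two column children lie between rungs of different limit colors, and these children are mixed. In the middle third, the child along the common edge of the two faces is mixed as well. Hence a mixed cell has at least five mixed children, and at least $5^i$ mixed descendants $i$ levels further down. By (\ref{E:rungs}) all of these have weight at least $1/1600$ for large $n$. For large $i$ this contradicts (\ref{E:total}). Thus there are no mixed cells.

It follows that the four bottom rungs of a column cell $Q$ have a common limit color $\kappa^-(Q)$, and the four top rungs have a common limit color $\kappa^+(Q)$. If $Q'$ is the column cell immediately above $Q$, then $\kappa^-(Q')=\kappa^+(Q)$, because their rungs share faces. If $Q'$ is a column child in the bottom third of $Q$, then one of its vertical faces lies in a bottom rung of $Q$, and so $\kappa^-(Q')=\kappa^+(Q')=\kappa^-(Q)$. The top third is symmetric. For the children $Q'$ in the middle third these facts give $\kappa^\pm(Q')=\kappa^\pm(Q)$. By induction, all rungs of a column cell contained in the lower half of $Q$ have limit color $\kappa^-(Q)$. In the upper half the limit color is $\kappa^+(Q)$.

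\emph{Step 3: Convergence on the bundle.} Let $Q$ be one of the three cells of level zero in $T$, and fix $k$. Let $Q'$ be a column cell of level $k$ in the lower half of $Q$. By (\ref{E:rungs}) and Lemma \ref{L:light} (i), for large $n$ the proportion of vertical lines of $Q'$ that are not entirely of color $\kappa^-(Q)$ is at most $1600\,w_n(Q')$. The same holds in the upper half with $\kappa^+(Q)$. Each $Q'$ accounts for measure $12^{-k}$ of the vertical bundle of $Q$, and the column cells in neither half account for $3^{-k}$ altogether. By (\ref{E:total}), for large $n$ this bundle has color $\kappa^-(Q)$ below the wall and $\kappa^+(Q)$ above it, except on a set of measure at most $(12800K+1)3^{-k}$. As $k$ is arbitrary, the measure of the exceptional set tends to zero.

By (\ref{E:change}), $\kappa^+(M-e_3)$ is black and $\kappa^-(M+e_3)$ is white. Hence $\kappa^-(M)$ is black and $\kappa^+(M)$ is white. Passing to a subsequence along which the exceptional measures are summable completes the proof.
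\end{proof}

\section{Fixed sets of nonexpanding maps}\label{S:fixed}

The result of this section is a unique continuation theorem. It requires no quantitative control of the inverse map.

\begin{theorem}\label{T:fixed}
Let $f:M\to\R^3$ be injective and nonexpanding, and suppose that $f(M^\circ)$ is an open subset of a union $X$ of grid cells of one level. If $f$ fixes a nonempty open subset of $M$, then $f$ is the identity.
\end{theorem}

We prepare the proof with two lemmas. The first lets a fixed set cross a wall.

\begin{lemma}\label{L:crosswall}
Let $g_k:M\to P$ be injective nonexpanding maps such that $g_k(M^\circ)$ is open in a union of grid cells of level zero that includes $M$. Suppose that $g_k\to g$ uniformly and that $g$ fixes $D\times[0,\frac12]$. Then $g$ fixes $B_0$.
\end{lemma}

\begin{proof}
The map $g$ is nonexpanding. By Lemma \ref{L:box} it fixes the bottom third of every wall cell of every level, and hence all of $M\cap\{x_3\leq\frac12\}$.

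Let $(a,b)$ be one of the intervals $(\frac13,\frac23)$ and $(\frac19,\frac29)$, let $l:=b-a$, and let $y\in\{\frac29,\frac13\}$. Consider the polygonal path
\[\gamma:\ (a,y,\tfrac12)\to(a,y,\tfrac12+\tfrac l2)\to(b,y,\tfrac12+\tfrac l2)\to(b,y,\tfrac12).\]
It lies in $M$ and has length $2l$. The curve $g\circ\gamma$ has the same endpoints and length at most $2l$. It lies in $P$, so $|x_3-\frac12|\geq l/2$ wherever $a<x_1<b$. Thus its first and third coordinates each have variation exactly $l$, and its second coordinate is constant. This leaves two possibilities: either $g$ fixes $\gamma$, or $g$ acts on $\gamma$ as the reflection in the plane $x_3=1/2$.

In the second case $g$ maps the midpoint $p$ of $\gamma$ to its mirror image $q$. Let $V$ be a small neighborhood of $q$ with closure in $M^\circ\cap\{x_3<\frac12\}$. The map $g$ fixes $\overline V$. So for large $k$ we have $g_k(\overline V)\subset M^\circ$, and $g_k(V)$ is open in $M$. By Lemma \ref{L:cover} (ii) the sets $g_k(V)$ eventually contain a fixed neighborhood of $q$, and hence they contain $g_k(p)$. This contradicts injectivity, because $p\notin V$.

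So $g$ fixes all four paths. They contain the upper vertices of $B_0$, and the lower vertices are fixed by hypothesis. Lemma \ref{L:box} gives the claim.
\end{proof}

The second lemma lets the fixed set of an isometry cross a face.

\begin{lemma}\label{L:crossface}
Let $Q$ and $Q'$ be distinct cells of the same level that share a face. If $f:Q\cup Q'\to M$ preserves the metric $d$ and fixes $Q'$, then it fixes $Q$.
\end{lemma}

\begin{proof}
We rescale so that $Q$ becomes $M$ and $Q'$ becomes $M-e_3$, and write $d'$ for the rescaled metric. Let $c\in D$ have no triadic coordinate, and put $\gamma(t):=f(c,t)$. Then $\gamma|_{[0,t]}$ has length at most $t$.

Let $\tau<1$ be such that $(\gamma_1,\gamma_2)$ stays in $(0,1)^2$ on $[0,\tau]$. Since $f$ is injective and fixes $Q'$, the curve $\gamma|_{[0,\tau]}$ lies in $Q$. Suppose that $\gamma_1(t)>c_1$ for some $t\leq\tau$. As $c_1$ is not triadic, there is $a\in C$ with $c_1<a<\gamma_1(t)$. By (\ref{E:replace}) the curve $(\max(\gamma_1,a),\gamma_2,\gamma_3)$ lies in $Q$. It joins the fixed point $q:=(a,c_2,0)$ to $\gamma(t)$ and has length at most $t$. On the other hand,
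\[d'(q,\gamma(t))=d'(q,(c,t))\geq t+a-c_1>t.\]
This is a contradiction. The other three directions are excluded in the same way, so $(\gamma_1,\gamma_2)=c$ on $[0,\tau]$.

By continuity it follows that $(\gamma_1,\gamma_2)=c$ on $[0,1]$, and then $\gamma_3(t)=d'(\gamma(0),\gamma(t))=t$. Such points $c$ are dense in $D$. Hence $f$ fixes the vertices of $Q$, and Lemma \ref{L:box} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:fixed}]
Let $\Omega$ be the interior of the fixed set of $f$ in $M$. The main point is the following local statement:
\begin{equation}\label{E:localclaim}
\text{if $x\in M^\circ\cap\overline\Omega$ and $X$ coincides with $M$ near $x$, then $x\in\Omega$.}
\end{equation}

Let $N$ be a small closed $d$-ball about $x$. Since $f$ fixes $x$ and does not increase lengths, it maps each small $d$-ball about $x$ into itself, and it is $1$-Lipschitz on $(N,d)$. The iterates of $f$ are injective on $N$, and they are open maps on the corresponding open ball. Their closure in $C(N,N)$ is a compact semigroup, and every compact semigroup contains an idempotent \cite{Nu52}. So there are integers $n_k\geq1$ such that $f^{n_k}$ converges uniformly to a $1$-Lipschitz map $R$ with $R\circ R=R$. Its image $F:=R(N)$ is its fixed set, and $\Omega\cap N\subset F$.

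Let $V$ be the intersection of $M$ with a small open box around $x$ whose faces lie in planes $x_i=t$ with $t\in3^{-n}(\Z+\frac12)$, for some large $n$. Then $\partial V$ is contained in finitely many similar copies of $W$. Hence the compact set $S:=R(\partial V)$ satisfies $\cH(S)<\infty$. If $y\in(F\cap V)\setminus S$, then Lemma \ref{L:cover} (ii) shows that a neighborhood of $y=R(y)$ lies in $R(\overline V)\subset F$. Therefore $F$ is both open and closed in $V\setminus S$. We color the points of $V\setminus S$ black if they lie in $F$ and white otherwise.

We claim that no cell in $V$ contains both colors. Otherwise Theorem \ref{T:cut}, applied within such a cell, gives charts $s_k$ such that the nonexpanding maps
\[R_k:=s_k^{-1}\circ R\circ s_k:M\to P\]
eventually fix almost every point of $L$ below the wall, and eventually move almost every point of $L$ above it. A subsequence converges uniformly to a map $g$ that fixes $D\times[0,\frac12]$. This map is also a uniform limit of maps of the form $s_k^{-1}\circ f^{n}\circ s_k$, so it fixes $B_0$ by Lemma \ref{L:crosswall}. Let $s$ be a chart of $B_0$. By Lemma \ref{L:stable}, for all large $k$ the map $R_k$ fixes $s(M\cap[\frac19,\frac89]^3)$. But this set contains a part of $L$ of positive measure above the wall. This contradiction proves the claim.

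Now choose a level so large that the union $Y$ of the cells of this level containing $x$ lies in $V$. The set $S$ has dimension at most $\alpha<\log8/\log3$, so it contains no face of a cell and has empty interior. One of the cells forming $Y$ meets $\Omega$ and therefore has black points. By the claim it lies in $F\cup S$, and hence in $F$. Any of the cells forming $Y$ that shares a face with it has black points too. By Lemma \ref{L:basic} (iii) we conclude that $Y\subset F$. For $p,q\in Y$ this gives
\[d(p,q)=\lim_{k\to\infty}d(f^{n_k}(p),f^{n_k}(q))\leq d(f(p),f(q))\leq d(p,q).\]
So $f$ preserves $d$ on $Y$. It fixes some small cell in $Y$, and the cells of that level in $Y$ are face-connected. By Lemma \ref{L:crossface} it fixes $Y$, which proves (\ref{E:localclaim}).

Finally let $n$ be so large that $X$ is a union of grid cells of level $n$ and $f$ fixes a cell $Q$ of level $n$. Let $Q'$ be another cell of level $n$ that shares a face with $Q$, and let $y$ be a point of this face not on an edge. Near $y$ the set $X$ coincides with $Q$ or with $Q\cup Q'$, and the first case is excluded by injectivity. So $Q'\subset X$, and $y\in\Omega$ by (\ref{E:localclaim}). Again by (\ref{E:localclaim}), the nonempty open set $\Omega\cap(Q')^\circ$ is closed in the connected set $(Q')^\circ$. Thus $f$ fixes $Q'$, and by Lemma \ref{L:basic} (iii) it fixes $M$.
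\end{proof}

\section{Lipschitz rigidity}\label{S:Lip}

Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $f$ is \emph{$\eta$-quasisymmetric} if
\[|f(x)-f(y)|\leq\eta\left(\frac{|x-y|}{|x-z|}\right)|f(x)-f(z)|\]
whenever $x\neq z$. Bi-Lipschitz maps are quasisymmetric. If $E\subset E'$ are subsets of the domain with $0<\diam E\leq\diam E'<\infty$, then by \cite[Proposition 10.8]{He01}
\begin{equation}\label{E:qs}
\frac{1}{2\eta(\diam E'/\diam E)}\leq\frac{\diam f(E)}{\diam f(E')}\leq\eta\left(\frac{2\diam E}{\diam E'}\right).
\end{equation}

\begin{definition}
A \emph{block} is a union of grid cells of level zero. By $\cQ_\eta$ we denote the set of $\eta$-quasisymmetric embeddings $f:M\to\R^3$ such that $f(M^\circ)$ is an open subset of some block.
\end{definition}

\begin{theorem}\label{T:Lip}
Every $f\in\cQ_\eta$ with $\lip(f)<\infty$ is the restriction of a triadic similarity.
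\end{theorem}

We begin with a compactness lemma and two facts about the geometry of $M$.

\begin{lemma}\label{L:compact}
Let $g_k\in\cQ_\eta$ be uniformly bounded with $\inf_k\diam g_k(M)>0$. Then a subsequence converges uniformly to a map $g\in\cQ_\eta$. If $V\supset M^\circ$ is open in $M$ and each $g_k(V)$ is open in a block, then so is $g(V)$.
\end{lemma}

\begin{proof}
The maps are equicontinuous by (\ref{E:qs}), and a nonconstant limit is again an $\eta$-quasisymmetric embedding. Only boundedly many grid cells are involved, so we may assume that the block does not depend on $k$. Openness of the image follows from Lemma \ref{L:cover} (ii) and the injectivity of $g$.
\end{proof}

\begin{lemma}\label{L:geometry}\mbox{}
\begin{enumerate}
\item[(i)] Every point of the bottom face of $M$ has $d$-distance at most $1/4$ from $D\times\{0\}$.
\item[(ii)] Let $c\in D$ have no triadic coordinate and let $0<t<1$. Then $t-\frac12$ is triadic if and only if $(c,t)$ has a neighborhood in $M$ in which every curve from $\{c\}\times[0,t)$ to $\{c\}\times(t,1]$ meets $D\times\{t\}$.
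\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta$ be the supremum of the distances in (i). A point of the bottom face is within distance $\delta/3$ of the copy of $D\times\{0\}$ in some child. For a corner child this copy is part of $D\times\{0\}$. For the other children each of its points is joined to $D\times\{0\}$ by a segment in $M$ of length at most $1/6$. Hence $\delta\leq\delta/3+1/6$, which is (i).

If $t-\frac12$ is triadic, then $(c,t)$ lies on the wall of a column cell. This cell is a neighborhood of $(c,t)$, and its wall is contained in $D\times\{t\}$. This gives one implication in (ii).

Suppose that $t-\frac12$ is not triadic. Then the distance from $3^{j-1}(t-\frac12)$ to $\Z$ exceeds $1/6$ for infinitely many $j$, that is, $t\notin\overline{G_j}$. For a large such $j$ let $(t_-,t_+)$ be the component of $\R\setminus\overline{G_j}$ containing $t$. Let $[a,a+3^{1-j}]$ be the interval of the construction of $C$ that contains $c_1$, and put $a':=a+\frac49 3^{1-j}$. Then $a'$ lies in $G_j$ and in no other $G_i$, and $t_\pm\notin G_i$ for $i\geq j$. Therefore the polygonal path
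\[(c_1,c_2,t_-)\to(a',c_2,t_-)\to(a',c_2,t_+)\to(c_1,c_2,t_+)\]
lies in $M$. It misses $D\times\{t\}$, and it shrinks to $(c,t)$ as $j\to\infty$.
\end{proof}

Now fix $f$ as in Theorem \ref{T:Lip} and write
\[\lip(f)=3^m\lambda,\qquad m\in\Z,\quad 1\leq\lambda<3.\]
An \emph{$m$-zoom} of $f$ is a map $s'\circ f\circ s$, where $s$ is a chart of a cell of level $n\geq m$ and $s'(x)=3^{n-m}Ax+b$, with a signed permutation matrix $A$ and $b\in\Z^3$. Note that $s'$ maps blocks to blocks. Let $\cZ$ be the set of nonconstant uniform limits of $m$-zooms of $f$. Every $g\in\cZ$ belongs to $\cQ_\eta$ and satisfies $\lip(g)\leq\lambda$. The set $\cZ$ is closed under $0$-zooms and under nonconstant uniform limits. Our aim is to show that $\lambda=1$ and that $\cZ$ contains the identity.

Put $M':=M\cap\{0<x_3<1\}$. Let $\cZ_0$ consist of those $g\in\cZ$ for which $g(M')$ is open in a block and there is $v\in\R^3$ with $|v|=\lambda$ and
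\begin{equation}\label{E:affine}
g(c,t)=g(c,0)+tv,\qquad c\in D,\quad 0\leq t\leq1.
\end{equation}
By Lemma \ref{L:compact}, every uniformly bounded sequence in $\cZ_0$ has a subsequence converging to an element of $\cZ_0$. Moreover, $\cZ_0$ is preserved by those $0$-zooms in which $s$ is the homothety onto a wall cell. We refer to these as \emph{wall zooms}.

\begin{lemma}\label{L:affine}
The set $\cZ_0$ is not empty.
\end{lemma}

\begin{proof}
Let $0<\varepsilon<1$. By the definition of $\lip(f)$, after subdividing an edge if necessary, there is $g\in\cZ$ with $|g(c,1)-g(c,0)|>\lambda-\varepsilon$ for $c=(0,0)$. The same then holds for all nearby $c\in D$. So the bounded function $\partial_3g$, defined almost everywhere on $L$, has norm greater than $\lambda-\varepsilon$ on a set of positive measure. By the martingale convergence theorem there are a vector $v$ with $\lambda-\varepsilon<|v|\leq\lambda$ and column cells $Q_k$ such that the mean of $|\partial_3g-v|$ over $L\cap Q_k$ tends to zero.

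Zooming in on the $Q_k$ by homotheties and passing to a limit, we obtain an element of $\cZ$ that satisfies (\ref{E:affine}) with this $v$. A further limit, as $\varepsilon\to0$, achieves $|v|=\lambda$. Finally we zoom in on $B_0$. Since $B_0$ without its top and bottom faces is an open subset of $M^\circ$, the result lies in $\cZ_0$.
\end{proof}

\begin{lemma}\label{L:normal}
There are $g\in\cZ_0$, whose block contains $M$, and a $\lambda$-Lipschitz homeomorphism $\chi$ of $D$ onto itself such that
\begin{equation}\label{E:normal}
g(c,t)=\left(\chi(c),\tfrac12+\lambda(t-\tfrac12)\right),\qquad c\in D,\quad 0\leq t\leq 1.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: The image of the wall contains a wall.} Take $g\in\cZ_0$, with block $X$. The set $S:=g(W)$ is a Cantor set with $\cH(S)<\infty$. Color a point $g(x)$, $x\in M'$, black if $x_3<1/2$ and white if $x_3>1/2$. Choose $p\in S$ whose coordinates are not all triadic. The cells of $X$ of a large level that contain $p$ lie in $g(M')$, and together they contain both colors. Any two of them have an edge in common, and this edge is not contained in $S$. Hence one of them contains both colors. Theorem \ref{T:cut}, applied within this cell, yields charts $s_k$ of cells $Q_k$ of $X$ with levels $n_k\to\infty$. For large $k$ the connected set $Q_k$ contains both colors, so it contains a point $g(x_k)$ with $x_k\in W$.

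For any $h\in\cZ_0$, $x\in W$ and $y\in M\setminus M'$, quasisymmetry gives
\[\tfrac12\leq|h(x+\tfrac12e_3)-h(x)|\leq\eta(1)\,|h(y)-h(x)|.\]
Fix $j$ with $3^{1-j}<1/(2\eta(1))$. By Lemma \ref{L:cover} (i), a cell of level $j$ of the block of $h$ that meets $h(W)$ is contained in $h(M')$.

Let $g_k=s_k'\circ g\circ r_k$ be a wall zoom, where $r_k$ is the homothety onto the wall cell of level $n_k-j$ that contains $x_k$. We choose $s_k'$ such that $s_k'\circ s_k(x)=3^{-j}(u+x)$ with $u\in\{0,\dots,3^j-1\}^3$. After passing to a subsequence, $u$ is constant and $g_k\to h\in\cZ_0$. The grid cell $Q^*:=3^{-j}(u+M)$ is contained in each $g_k(M')$, hence in $h(M)$, and $g_k^{-1}\to h^{-1}$ on $Q^*$. By the choice of $s_k$ and by continuity, the third coordinate of $h^{-1}$ is at most $1/2$ on the lower half of the vertical bundle of $Q^*$ and at least $1/2$ on the upper half. So the wall $W^*$ of $Q^*$ satisfies
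\begin{equation}\label{E:wallinwall}
W^*\subset h(W).
\end{equation}

\emph{Step 2: Lines go to vertical lines.} Let $v$ be the vector that belongs to $h$ in (\ref{E:affine}). Let $B^*:=3^{-j}(u+B_0)$, and let $p^*\in W^*$ be the midpoint of a vertical edge of $B^*$. Near $p^*$ the block of $h$ coincides with $B^*$. By (\ref{E:affine}) and (\ref{E:wallinwall}) we have $p^*+tv\in B^*$ for all small $t$ of either sign. This forces $v_1=v_2=0$. Reflecting the target if necessary, we may assume that $v=\lambda e_3$.

If $x\in W$ is close to $h^{-1}(p^*)$, the image of the line through $x$ is a vertical segment that meets the plane of $W^*$ close to $p^*$, and therefore in a point of $W^*$. By (\ref{E:wallinwall}) and injectivity this point is $h(x)$. So $h$ maps a neighborhood of $h^{-1}(p^*)$ in $W$ into $W^*$.

We perform a wall zoom of $h$, by homotheties, on a small wall cell containing $h^{-1}(p^*)$, and we call the result $g$ again. The zoom turns $W^*$ into a set $W^{**}$ that is a union of walls of cells of level zero of the new block, at mutual distance at least one. We may assume that it lies in the plane $x_3=1/2$. Then
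\begin{equation}\label{E:exact}
g(W)=W^{**}\cap g(M),
\end{equation}
and (\ref{E:normal}) holds with an embedding $\chi:D\to\R^2$.

\emph{Step 3: The range of $\chi$.} Any two points $(c,0)$ and $(c',0)$ of $D\times\{0\}$ are joined in $M$ by two segments of total length $|c-c'|$. So $\chi$ is $\lambda$-Lipschitz. Any two points of $D$ are joined by a finite chain in $D$ with steps at most $1/3$, and $\lambda/3<1$. Hence $g(W)$ lies in a single one of the walls that form $W^{**}$. After an integer translation this wall is $W$, so that the block contains $M$ and $\chi(D)\subset D$.

By (\ref{E:normal}) and Lemma \ref{L:geometry} (i), the third coordinate of $g$ is at most $\frac12-\frac\lambda2+\frac\lambda4\leq\frac14$ on the bottom face of $M$. Likewise it is at least $\frac34$ on the top face. The connected subset
\[\left(D\times[\tfrac12,\tfrac23]\right)\cup\left(C\times[0,1]\times\{\tfrac23\}\right)\cup\left([0,1]\times C\times\{\tfrac23\}\right)\]
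of $M$ therefore misses $g(\partial M')$, and it meets $g(M')$. By Lemma \ref{L:cover} (i) it lies in $g(M')$. In particular $W\subset g(M)$, and (\ref{E:exact}) gives $\chi(D)=D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Lip}]
Let $g$ and $\chi$ be as in Lemma \ref{L:normal}. The points of $D$ with a triadic coordinate form a meager subset, so there is $c\in D$ such that neither $c$ nor $\chi(c)$ has a triadic coordinate. For $|t|<1/6$ the map $g$ takes a neighborhood of $(c,\frac12+t)$ in $M$ homeomorphically onto a neighborhood of $(\chi(c),\frac12+\lambda t)$ in $M$. It respects the vertical lines and the horizontal sections of $L$ through these points. By Lemma \ref{L:geometry} (ii), $t$ is triadic if and only if $\lambda t$ is. So both $\lambda$ and $1/\lambda$ are triadic, which means that $\lambda$ is a power of $3$. Thus $\lambda=1$.

Now $\chi$ is a $1$-Lipschitz map of $D$ onto itself. The only pairs of points at distance $2$ in $D$ are the two pairs of opposite corners, so $\chi^{-1}$ permutes these pairs. Hence $\chi$ agrees on the corners with a symmetry of the square. After composing with a symmetry of the cube, $g$ fixes the vertices of $M$, and by Lemma \ref{L:box} it is the identity.

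Consequently some $m$-zoom $s'\circ f\circ s$ is within $1/100$ of the identity. It is nonexpanding because $\lambda=1$, so it fixes a nonempty open set by Lemma \ref{L:stable}. The triadic similarity $\sigma:=s\circ s'$ has ratio $3^{-m}$, and it maps each block onto a union of grid cells of one level. Thus $\sigma\circ f$ satisfies the hypotheses of Theorem \ref{T:fixed}, and $f=\sigma^{-1}$ on $M$.
\end{proof}

To pass to open subsets we use the following observation.

\begin{lemma}\label{L:glue}
Let $U\subset M$ be open and connected, and let $f:U\to\R^3$ be injective. If $f$ agrees with a triadic similarity on each cell in $U$, then it agrees with a single triadic similarity on $U$.
\end{lemma}

\begin{proof}
The similarities that belong to two cells with a common face agree on the plane of this face. So they are equal or differ by the reflection in this plane. The reflection exchanges the two cells, so the second case contradicts injectivity. By Lemma \ref{L:basic} (iii) the similarity is locally constant on $U$.
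\end{proof}

\begin{corollary}\label{C:local}
Let $f$ be a quasisymmetric homeomorphism between connected open subsets of $M$. If $f$ is locally Lipschitz, then it is the restriction of a triadic similarity. In particular this holds for every bi-Lipschitz homeomorphism between such sets.
\end{corollary}

\begin{proof}
For each chart $s$ of a cell in the domain, Theorem \ref{T:Lip} applies to $f\circ s$. Now use Lemma \ref{L:glue}.
\end{proof}

\begin{corollary}\label{C:global}
The bi-Lipschitz homeomorphisms of $M$ onto itself are exactly the $48$ symmetries of the cube. The sponge is not bi-Lipschitz equivalent to the limit set of a Kleinian group in any dimension, nor to the boundary of a hyperbolic group with a visual metric.
\end{corollary}

\begin{proof}
A similarity that maps $M$ onto itself preserves its convex hull $[0,1]^3$. A Kleinian or hyperbolic group acts by bi-Lipschitz maps on its limit set or boundary. If this set is infinite, the action has infinite orbits.
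\end{proof}

\begin{remark}
There are only countably many triadic similarities. So by Corollary \ref{C:local} a point of $M$ can be moved to only countably many other points by local bi-Lipschitz homeomorphisms. This should be compared with the topological homogeneity of $M$.
\end{remark}

\section{Distortion of Hausdorff dimension}\label{S:dimension}

By Theorem \ref{T:Lip}, a quasisymmetric map that is not a similarity has unbounded stretch. A compactness argument improves this to growth by a power on a large set. We write $\dim$ for Hausdorff dimension.

\begin{theorem}\label{T:dimension}
For every $\eta$ there is $\varepsilon\in(0,1)$ with the following property. Let $f$ be an $\eta$-quasisymmetric homeomorphism between connected open subsets of $M$ that is not the restriction of a triadic similarity. Then there are a compact subset $E$ of its domain with $\dim E\geq\varepsilon$ and a constant $c>0$ such that
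\begin{equation}\label{E:power}
|f(x)-f(y)|\geq c\,|x-y|^{1-\varepsilon},\qquad x,y\in E.
\end{equation}
In particular $\dim f(E)\geq(1-\varepsilon)^{-1}\dim E>\dim E$.
\end{theorem}

By Lemma \ref{L:glue} it suffices to prove the assertion for a map $f\in\cQ_\eta$ that is not a triadic similarity. Fix such a map. For a cell $Q$ put
\[\rho(Q):=\frac{\diam f(Q)}{\diam Q}.\]
By (\ref{E:qs}), a child $Q'$ of $Q$ satisfies $c_\eta\rho(Q)\leq\rho(Q')\leq3\rho(Q)$, where $c_\eta>0$ depends only on $\eta$. The \emph{depth} of a descendant of $Q$ is the difference of their levels. From now on we consider only cells with $\diam f(Q)\leq2$.

We call $Q$ \emph{good} if some triadic similarity $\sigma$ maps $Q$ onto a grid cell and satisfies
\[|f-\sigma|\leq\tfrac1{100}\diam\sigma(Q)\quad\text{on }Q.\]
Otherwise we call it \emph{bad}. If $Q$ and its child $Q'$ are good, with similarities $\sigma$ and $\sigma'$, then $\sigma=\sigma'$. Indeed, let $a$ and $a'$ be the side lengths of $\sigma(Q')$ and $\sigma'(Q')$. Then $|\sigma-\sigma'|\leq(9a+3a')/100$ on $Q'$. Since $a/a'$ is a power of $3$, this forces $a=a'$. The two images of a vertex of $Q'$ are then points of $a\Z^3$ at distance less than $a$, so they coincide.

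If all sufficiently small cells were good, $f$ would therefore be a similarity on each of them. Then $\lip(f)$ would be finite, contrary to Theorem \ref{T:Lip}. So bad cells exist.

\begin{lemma}\label{L:bad}
There is an integer $m$, depending only on $\eta$, such that every bad cell $Q$ has
\begin{enumerate}
\item[(i)] a bad descendant $Q'$ of depth at most $m$ with $\rho(Q')\geq2\rho(Q)$,
\item[(ii)] two disjoint bad descendants of depth at most $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q_k$ be bad cells for maps $f_k\in\cQ_\eta$, with charts $s_k$. Choose integers $l_k\geq0$ and vectors $b_k\in\Z^3$ such that the maps $g_k:=3^{l_k}f_k\circ s_k+b_k$ are uniformly bounded and $2\leq\diam g_k(M)\leq6$. By Lemma \ref{L:compact} we may assume that $g_k\to g\in\cQ_\eta$. We claim that
\begin{equation}\label{E:notLip}
\lip(g)=\infty.
\end{equation}
If not, $g$ is a triadic similarity by Theorem \ref{T:Lip}. Its ratio is one because $\diam M=3$, so $g(M)=b+M\subset P$ for some $b\in\R^3$. A vertical unit segment in $P$ passes through a height in $\Z+\frac12$, and hence lies over $\Z^2+D$. Using all three directions we find that $b_i+C\subset\Z+C$ for each $i$. The image of $C$ in $\R/\Z$ has a unique longest complementary interval, so $b\in\Z^3$. But then $Q_k$ is good for large $k$. This proves (\ref{E:notLip}).

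It follows that there is $m_1$, depending only on $\eta$, such that every bad cell $Q$ has a descendant $Q''$ of depth at most $m_1$ with $\rho(Q'')\geq12\rho(Q)$. For otherwise we could choose $Q_k$ without such a descendant of depth at most $k$, and $\lip(g)$ would be finite. Let $Q'$ be the last bad cell in the chain of cells from $Q$ to $Q''$. The later cells of the chain, if any, are good with one and the same similarity, so their values of $\rho$ differ by a factor less than $2$. Hence $\rho(Q'')\leq6\rho(Q')$, and (i) follows.

Suppose that (ii) fails for every $m$. Then we can choose $Q_k$ such that any two of its bad descendants of depth at most $k$ meet. By (i), it has a bad descendant of depth between $k-m_1$ and $k$. We may assume that the preimages of these descendants under $s_k$ shrink to a point $x\in M$. Let $Q$ be a cell that does not contain $x$, and fix $i$. For large $k$ the cell $s_k(Q)$ and all its descendants of depth at most $i$ are good for $f_k$, with the same similarity. Letting $k\to\infty$ and then $i\to\infty$, we see that $g$ is a similarity on $Q$.

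By Lemma \ref{L:basic} (iii), the ratio of these similarities is a locally constant function on $M\setminus\{x\}$. This set is connected, since the sponge has no cut points \cite{An58}. So the ratio is constant and $\lip(g)<\infty$, contrary to (\ref{E:notLip}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dimension}]
Apply part (ii) of Lemma \ref{L:bad} to a bad cell $Q$, and then apply part (i) repeatedly to each of the two resulting cells. The first operation decreases $\rho$ at most by a factor depending on $\eta$. Hence there is $m'$, depending only on $\eta$, such that $Q$ has two disjoint bad descendants of depth at most $m'$ on which $\rho$ is at least $2\rho(Q)$.

Starting from one bad cell, we obtain cells $Q_\omega$ indexed by the finite binary words $\omega$. Put
\[E:=\bigcap_{i\geq0}\ \bigcup_{|\omega|=i}Q_\omega,\qquad\varepsilon:=\frac{\log2}{m'\log3}.\]
We have $\rho(Q_\omega)\geq2^{|\omega|}\rho(Q_\emptyset)$ and $\diam Q_\omega\geq3^{-m'|\omega|}\diam Q_\emptyset$. Therefore
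\[\diam f(Q_\omega)\geq c'(\diam Q_\omega)^{1-\varepsilon}\]
with $c'>0$ independent of $\omega$. Given distinct $x,y\in E$, let $Q_\omega$ be the smallest cell of the construction that contains both. Disjoint cells of level at most $n$ have distance at least $3^{-n}$, so
\begin{equation}\label{E:separated}
3^{-m'-1}\diam Q_\omega\leq|x-y|\leq\diam Q_\omega.
\end{equation}
Together with (\ref{E:qs}) this proves (\ref{E:power}).

By (\ref{E:separated}), the probability measure on $E$ that gives mass $2^{-|\omega|}$ to each $Q_\omega$ gives mass $O(r^\varepsilon)$ to sets of diameter $r$. Hence $\dim E\geq\varepsilon$. The last assertion holds because $f^{-1}$ is H\"older continuous of order $(1-\varepsilon)^{-1}$ on $f(E)$.
\end{proof}

\begin{corollary}\label{C:equivalent}
For a quasisymmetric homeomorphism $f$ of $M$ onto itself the following are equivalent.
\begin{enumerate}
\item[(i)] $f$ is one of the $48$ symmetries of the cube.
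\item[(ii)] $f$ is Lipschitz.
\item[(iii)] $f$ is H\"older continuous of every order less than one.
\item[(iv)] $\dim f(E)\leq\dim E$ for every compact set $E\subset M$.
\end{enumerate}
\end{corollary}

\begin{proof}
Each of the first three statements implies the next, and (iv) implies (i) by Theorem \ref{T:dimension}.
\end{proof}

\begin{remark}
We do not know whether (iv) holds for every quasisymmetric homeomorphism of $M$. Nor do we know whether $\varepsilon$ in Theorem \ref{T:dimension} can be chosen independently of $\eta$, or whether every Lipschitz homeomorphism of $M$ is an isometry. In the proof of Theorem \ref{T:Lip}, quasisymmetry serves only to prevent the zooms from collapsing.
\end{remark}

\section{Appendix}\label{S:App}

We verify the four statements of Lemma \ref{L:basic}. Statement (iii) is a form of the non-diagonality condition of Barlow and Bass \cite{BB99}.

\begin{proof}[Proof of Lemma \ref{L:basic}]
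(i) The edges of the $20$ cells of level one form a connected graph in $M$ that contains the vertices of $M$. So there is a constant $K$ such that any vertex of a cell of level $n$ is joined to any vertex of any of its children by a path in the cell of length at most $K3^{-n}$. Summing over levels, we see that cells of level $n$ have $d$-diameter at most $3K3^{-n}$. If $|x-y|<3^{-n}$, then two cells of level $n$ that contain $x$ and $y$, respectively, have a common vertex. Hence $d(x,y)\leq6K3^{-n}$, and (i) follows.

(ii) By (\ref{E:replace}), truncating each coordinate to the interval $[3^{-k},1-3^{-k}]$ defines a retraction of $M$ onto $M\cap[3^{-k},1-3^{-k}]^3$. These sets are therefore connected, and they increase to $M^\circ$. The retractions converge to the identity, so $M^\circ$ is dense.

(iii) For an interval $I=3^{-n}[k,k+1]\subset[0,1]$ let $J(I)$ be the set of those $j\leq n$ for which $G_j$ contains the interior of $I$. A product of three such intervals is the cube of a cell if and only if the three sets $J(I)$ are pairwise disjoint. For two adjacent intervals one of the sets $J(I)$ contains the other, because their common endpoint lies on the boundary of at most one $G_j$. Given $x\in M$, choose for each coordinate an interval $I$ containing it with $J(I)$ minimal. Starting from any cell of level $n$ that contains $x$, we can replace its three intervals by the chosen ones, one at a time. Each step leaves the cell unchanged or leads to a cell that contains $x$ and shares a face with it. This proves the first assertion, and the second follows because $M$ is connected.

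(iv) On the cube of each cell of level $n$ let $f_n$ be the multilinear interpolation of the values of $f$ at the vertices. This defines a continuous map on the union of these cubes. On each cube a partial derivative of $f_n$ is a convex combination of difference quotients of $f$ along edges, so $f_n$ is $\lip(f)$-Lipschitz there. All points of $M$ sufficiently close to a given point lie in a common cube with it. Hence the pointwise Lipschitz constant of $f_n$ on $M$ is everywhere at most $\lip(f)$, and $\length(f_n\circ\gamma)\leq\lip(f)\length(\gamma)$. Since $f_n\to f$ uniformly on $M$, the claim follows from the lower semicontinuity of length. The last assertion follows from (i).
\end{proof}

\end{document}
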